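\documentclass[11pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\bf The corona theorem fails on the infinite dimensional polydisc and ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the corona theorem fails, already for two functions, on the infinite dimensional polydisc, on the unit ball of Hilbert space, and on the unit ball of every $\ell^p$. The main step shows that the corona constants of the polydisc and the Euclidean ball of $\C^d$ admit no bound independent of $d$. We also show that the spectral mapping theorem for Beurling quotient modules, valid over every finite dimensional polydisc, fails over the infinite dimensional one.
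\end{abstract}

\bigskip
\noindent{\bf 2020 MSC}. 46J15, 32A38, 46G20, 47A13

\bigskip
\noindent{\bf Key Words}. Corona problem, polydisc, Hilbert ball, quotient module

\section{Introduction}

We write $\D$ for the open unit disc, $\T$ for its boundary, and $\B_d$ for the Euclidean unit ball of $\C^d$. The open unit ball of a complex Banach space $X$ is denoted by $B_X$. Thus $B_{c_0}$ is the infinite dimensional polydisc and $B_{\ell^2}$ is the Hilbert ball. The algebra of bounded holomorphic functions on a domain $\Omega$ is $H^\infty(\Omega)$.

The Hardy space $H^2(\D^d)$ is a Hilbert module \cite{DP} over $H^\infty(\D^d)$. A submodule $\mathcal M$ determines a quotient module $\mathcal N=\mathcal M^\perp$, on which a function $f$ acts by
$$S_f=P_{\mathcal N}M_f|_{\mathcal N}.$$
A basic aim of the theory is to read the properties of these operators from the zeros of $\mathcal M$. Wang and Zhao \cite{WZ} did this for homogeneous ideals. They characterized the essentially normal quotients, and identified the essential spectrum with the boundary of the zero variety. Their criterion has recently been extended to all polynomial ideals in two variables \cite{GWZ}, and proofs of Arveson's conjecture on the ball have appeared in \cite{BD,DFT}. Quotients with non-polynomial generators are studied in \cite{WZZ}.

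For polynomial ideals, the passage from zeros to operators rests on Hilbert's Nullstellensatz. For bounded generators, the corresponding statement is the corona theorem, and this is the subject of the present paper.

\begin{defi}
Let $0<\delta<1$. Holomorphic functions $f_1,f_2$ on $\Omega$ form a $\delta$-corona pair if $\delta\le\max\{|f_1|,|f_2|\}\le1$ on $\Omega$. The corona constant $C(\Omega,\delta)\le\infty$ is the infimum of the numbers $C$ such that, for every $\delta$-corona pair, the equation
\begin{equation}\label{eq:bezout}
f_1g_1+f_2g_2=1
\end{equation}
has a holomorphic solution with $|g_1|,|g_2|\le C$.
\end{defi}

Carleson \cite{Car} proved that $C(\D,\delta)<\infty$, and that $\D$ is dense in the maximal ideal space of $H^\infty(\D)$. The corona theorem fails on certain Riemann surfaces, by an example of Cole \cite[Chapter 4]{Ga}, and on certain non-convex pseudoconvex domains \cite{FS}. On the polydisc the problem can be solved in $H^p$ for finite $p$ \cite{Li,Lin,TW}. We refer to \cite{DKSTW} for the history. For unit balls of Banach spaces, research has concentrated on a weak form of the corona theorem, the cluster value theorem, which holds for $H^\infty(B_{c_0})$ \cite{ACGLM}. To our knowledge the corona problem itself has not been decided for any Banach space of dimension greater than one. Our main result decides it for the classical infinite dimensional spaces.

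\begin{thm}\label{thm:main}
Let $X$ be $c_0$ or $\ell^p$ with $1\le p\le\infty$, and let $0<\delta<1$. There is a $\delta$-corona pair on $B_X$ for which (\ref{eq:bezout}) has no solution in $H^\infty(B_X)$. In particular, $B_X$ is not dense in the maximal ideal space of $H^\infty(B_X)$.

Moreover, every infinite dimensional complex Banach space has an equivalent norm for which the same conclusion holds.
\end{thm}

Behind this lies a finite dimensional statement. Notice that $\sqrt d\,\B_d$ is the ball circumscribed about $\D^d$.

\begin{thm}\label{thm:finite}
Let $0<\delta<1$ and $K>0$. For some $d$ there is a $\delta$-corona pair on $\sqrt d\,\B_d$ such that every holomorphic solution of (\ref{eq:bezout}) on $\D^d$ satisfies $\sup_{\D^d}|g_2|\ge K$. Consequently
$$\lim_{d\to\infty}C(\D^d,\delta)=\lim_{d\to\infty}C(\B_d,\delta)=\infty.$$
\end{thm}

The proofs use pairs of functions with the following property. It produces corona pairs and, unlike the corona condition itself, it survives multiplication with no loss in the constants.

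\vskip2mm
\noindent{\bf Condition A.} {\it A pair of functions $(P,Q)$ satisfies Condition A on a set if $|P|\le1$ and $|Q|\le1$ there, and $|Q|\ge|P|^2$ at each point where $|P|\ge1/2$.}

\begin{rem}
\begin{itemize}
\item[1)] We do not decide whether $C(\D^d,\delta)$ or $C(\B_d,\delta)$ is finite for a fixed $d\ge2$.
\item[2)] Skoda's division theorem \cite{Sk} solves (\ref{eq:bezout}) in the Bergman space of any bounded pseudoconvex domain, with normalized volume, with a bound depending only on $\delta$. Theorem \ref{thm:finite} shows that no such bound exists in the supremum norm, even on the ball.
\item[3)] As in Cole's example, we average a solution over a symmetry group and then glue together increasingly bad examples. Lemma \ref{lem:noinverse} adapts the symmetrization method of Minsky and Papert \cite{MP}, and is modelled on the degree lower bound for the subset sum problem in \cite{IPS}.
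\end{itemize}
\end{rem}

On the polydisc the obstruction is already visible in the Hardy module. Let $C_2(d,\delta)$ be the least $C$ such that, for each $\delta$-corona pair on $\D^d$ and each $h\in H^2(\D^d)$, the equation $f_1g_1+f_2g_2=h$ has a solution with $\|g_1\|^2+\|g_2\|^2\le C^2\|h\|^2$. Let $H^2(\D^\infty)$ be the closure of the analytic polynomials in $L^2(\T^\infty)$. Its multiplier algebra is $H^\infty(B_{c_0})$ \cite{HLS}.

\begin{thm}\label{thm:hardy}
\begin{itemize}
\item[1)] For each $\delta$ we have $C_2(d,\delta)=O(d^{1/2})$. For each $0<\theta<1/2$ there are $\delta,a>0$ such that $C_2(d,\delta)\ge ad^\theta$ and $C(\D^d,\delta)\ge ad^\theta$ for all $d$.
\item[2)] Let $d<\infty$, let $\Theta$ be inner, and let $f\in H^\infty(\D^d)$. On the quotient module $H^2(\D^d)\ominus\Theta H^2(\D^d)$,
\begin{equation}\label{eq:spectrum}
\sigma(S_f)=\{\zeta\in\C:\ \inf(|\Theta|+|f-\zeta|)=0\}.
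\end{equation}
\item[3)] There are inner functions $\Theta,Q\in H^\infty(B_{c_0})$ with $\inf_{B_{c_0}}(|\Theta|+|Q|)>0$ such that $S_Q$ is not invertible on $H^2(\D^\infty)\ominus\Theta H^2(\D^\infty)$.
\end{itemize}
\end{thm}

For $d=1$, formula (\ref{eq:spectrum}) is due to Fuhrmann \cite{Fu}, and for finite $d$ it is a standard consequence of the $H^2$ corona theorem. The upper bound in 1) is obtained one variable at a time, in the spirit of \cite{TW}. The new assertions are the lower bounds and 3).

\vskip2mm
The paper is arranged as follows. Section 2 derives lower bounds for solutions from a purely algebraic obstruction on a finite set. Section 3 constructs polynomials exhibiting this obstruction and proves Theorem \ref{thm:finite}. Theorem \ref{thm:main} is proved in Section 4, and Section 5 treats the Hardy module and its quotients.

\section{The obstruction to a bounded solution}

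We start with the elementary properties of Condition A.

\begin{lem}\label{lem:A}
\begin{itemize}
\item[1)] If the pairs $(P_k,Q_k)$ satisfy Condition A, then so does $(\prod P_k,\prod Q_k)$, provided the products converge.
\item[2)] For each $0<\delta<1$ there is $\lambda\in(0,1)$ such that
\begin{equation}\label{eq:pair}
f_1=\frac{P-\lambda}{1-\lambda P},\qquad f_2=Q
\end{equation}
is a $\delta$-corona pair whenever $P,Q$ are holomorphic and satisfy Condition A.
\end{itemize}
\end{lem}
\begin{proof}
If $|\prod P_k|\ge1/2$ at a point, then every $|P_k|\ge1/2$ there. This gives 1). For 2), take $\lambda$ so close to $1$ that
$$\frac{\lambda-\delta}{1-\lambda\delta}\ge\max\{1/2,\sqrt\delta\}.$$
At a point where $|f_1|<\delta$, the left side is a lower bound for $|P|$, and hence $|Q|\ge\delta$.
\end{proof}

A solution of (\ref{eq:bezout}) for the pair (\ref{eq:pair}) satisfies $Qg_2=1$ on the hypersurface $\{P=\lambda\}$. We shall force every function with this property to be large.

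Given positive rational numbers $\pi_1,\ldots,\pi_k$ with sum $1$, put
$$\|x\|_\pi^2=\sum_i\pi_i|x_i|^2,\qquad x\in\C^k.$$

\begin{defi}\label{def:block}
Let $F,G$ be homogeneous polynomials of the same degree $N\ge1$ on $\C^k$, and let $Z\subset\T^k$ be finite and nonempty. We call $(F,G,Z)$ a block of order $M$ if
\begin{itemize}
\item[1)] for some $\pi$ as above, $(F,G)$ satisfies Condition A on $\{\|x\|_\pi=1\}$;
\item[2)] $F=1$ and $|G|=1$ on $Z$;
\item[3)] for $0\le m<M$, no homogeneous polynomial $h$ of degree $mN$ satisfies $Gh=1$ on $Z$.
\end{itemize}
\end{defi}

Item 3) involves no estimate. The next proposition converts it into one by taking tensor powers. We write $\one=(1,\ldots,1)$.

\begin{prop}\label{prop:amplify}
Suppose that a block of order $M$ exists, and let $0<\tau<1$. Then there are an integer $d$, a number $r\in(0,1)$ and polynomials $P,Q$ on $\C^d$ such that
\begin{itemize}
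\item[1)] $(P,Q)$ satisfies Condition A on $\sqrt d\,\B_d$, and $P(\one)=Q(\one)=1$;
\item[2)] if $0<|\lambda|\le\tau^2$, and $g$ is holomorphic on $r\D^d$ with $Qg=1$ on $\{P=\lambda\}\cap r\D^d$, then
$$\sup_{r\D^d}|g|\ge\frac{1-\tau}{2\tau^M}.$$
\end{itemize}
\end{prop}
\begin{proof}
Give the homogeneous polynomials of degree $mN$ on $\C^k$ the supremum norm over $\overline\D^k$. Let $\kappa_m$ be the norm, on this space, of the functional
$$\Lambda(h)=\frac1{|Z|}\sum_{x\in Z}G(x)h(x).$$
Clearly $\kappa_m\le1$. The space is finite dimensional, so the norm is attained. If $\kappa_m=1$, then $Gh$ is a unimodular constant on $Z$ for an extremal $h$. Hence $\kappa_m<1$ for $m<M$, and we can fix $\nu\ge1$ with
\begin{equation}\label{eq:nu}
\sum_{m=0}^\infty\tau^m\kappa_m^\nu\le\frac{2\tau^M}{1-\tau}.
\end{equation}
Define $r$ by $r^{N\nu}=\tau$. For $x=(x_1,\ldots,x_\nu)\in(\C^k)^\nu$, set
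$$P(x)=\prod_{j=1}^\nu F(x_j),\qquad Q(x)=\prod_{j=1}^\nu G(x_j).$$

Consider the ellipsoid $\mathcal E=\{\nu^{-1}\sum_j\|x_j\|_\pi^2<1\}$. On $\mathcal E$ the function $\beta=\prod_j\|x_j\|_\pi^N$ is at most $1$, by the inequality of arithmetic and geometric means. Where $\beta\ne0$, the pair $(P,Q)$ is the product of $(\beta,\beta)$ and the pairs $(F,G)$ evaluated at $x_j/\|x_j\|_\pi$. Where $\beta=0$, both $P$ and $Q$ vanish. By Lemma \ref{lem:A}, $(P,Q)$ satisfies Condition A on $\mathcal E$.

Let $0<|\lambda|\le\tau^2$. Suppose that $g$ is holomorphic on $r\D^{k\nu}$, that $|g|\le K$, and that $Qg=1$ on $\{P=\lambda\}$. Let $g_m$ be the part of the Taylor series of $g$ that is homogeneous of degree $mN$ in each $x_j$. Cauchy's estimate gives
$$|g_m|\le Kr^{-mN\nu}=K\tau^{-m}\quad\text{on }\overline\D^{k\nu}.$$
Applying $\Lambda$ successively in $x_1,\ldots,x_\nu$, we obtain
\begin{equation}\label{eq:tensor}
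\Big|\frac1{|Z|^\nu}\sum_{x\in Z^\nu}Q(x)g_m(x)\Big|\le K\tau^{-m}\kappa_m^\nu.
\end{equation}

Choose $\mu$ with $\mu^{N\nu}=\lambda$, so that $|\mu|<r$, and let
$$\Gamma=\{\omega\in\T^\nu:(\omega_1\cdots\omega_\nu)^N=1\}.$$
Take $x\in Z^\nu$ and $\omega\in\Gamma$. At $y=(\mu\omega_1x_1,\ldots,\mu\omega_\nu x_\nu)$ we have $P(y)=\lambda$ and $Q(y)=\lambda Q(x)$. Thus $\lambda Q(x)g(y)=1$. Integrate this identity over $\Gamma$. A character $\omega^\alpha$ is trivial on $\Gamma$ exactly when $\alpha$ is an integer multiple of $(N,\ldots,N)$, so
$$1=\sum_{m=0}^\infty\lambda^{m+1}Q(x)g_m(x).$$
Averaging over $Z^\nu$ and using (\ref{eq:tensor}) and (\ref{eq:nu}), we find
$$1\le K\sum_{m=0}^\infty\tau^m\kappa_m^\nu\le\frac{2K\tau^M}{1-\tau}.$$
This is the estimate in 2).

It remains to normalize. We rotate the coordinates so that a point of $Z^\nu$ becomes $\one$, and multiply $Q$ by a unimodular constant. Then $P(\one)=Q(\one)=1$, and the properties above are preserved. Since the weights are rational, we can write $\mathcal E=\{\sum_i d_i|y_i|^2<d\}$ with positive integers $d_i$ whose sum is $d$. Divide the coordinates of $\C^d$ into groups of sizes $d_i$. Let $A:\C^d\to\C^{k\nu}$ take the mean of each group, and let $R:\C^{k\nu}\to\C^d$ repeat the $i$-th coordinate $d_i$ times. Then
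$$A(\sqrt d\,\B_d)\subset\mathcal E,\qquad R(r\D^{k\nu})\subset r\D^d,\qquad AR=\mathrm{Id},\qquad A\one=\one.$$
Therefore $P\circ A$ and $Q\circ A$ satisfy 1) and 2).
\end{proof}

\section{Construction of blocks of arbitrary order}

In this section we build two polynomials that attain their maximum modulus on the same large finite set. On that set their quotient is a power of a coordinate $t$, while $1/t$ agrees with no polynomial of small degree. Both will be small perturbations of a polynomial that peaks on the vertices of a cube.

Fix $M\ge1$, and put
$$N=M+12,\qquad D=MN,\qquad n=2D+1.$$
For $(t,s)\in\C\times\C^n$ write
$$q=\frac1n\sum_{j=1}^ns_j^2,\qquad\rho=\frac1n\sum_{j=1}^n|s_j|^2,\qquad L=\sum_{j=1}^ns_j.$$
On $\C^{n+2}$ we use the norm
$$\|(x_0,t,s)\|_\pi^2=\frac{(N-5)|x_0|^2+|t|^2+4\rho}{N}.$$
For a polynomial $f(t,s)$ of degree at most $N$, let $\tilde f=x_0^Nf(t/x_0,s/x_0)$ be its homogenization. The function $u_f=|\tilde f(x)|^2/\|x\|_\pi^{2N}$ is smooth on the projective space $\mathbb P^{n+1}$. As an element of $C^2(\mathbb P^{n+1})$, it depends continuously on the coefficients of $f$. In the chart $x_0=1$,
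$$u_f=|f|^2\Big(\frac{N-5+|t|^2+4\rho}{N}\Big)^{-N}.$$

For real $\eps$ consider the finite set
$$Z_\eps=\Big\{(t,s):\ s\in\{-1,1\}^n,\ \ t=\frac{1+i\eps L}{1-i\eps L}\Big\}\subset\T^{n+1}.$$
Logarithmic differentiation shows that, at a point of $Z_\eps$, we have $u_f=1$ and $du_f=0$ if and only if
\begin{equation}\label{eq:critical}
|f|=1,\qquad\partial_tf=\bar tf,\qquad\partial_{s_j}f=\frac4ns_jf\quad(1\le j\le n).
\end{equation}

\begin{lem}\label{lem:peak}
There is a polynomial $f_0$ of degree at most $7$ such that $f_0=1$ on $Z_0$, $u_{f_0}<1$ on $\mathbb P^{n+1}\setminus Z_0$, and the real Hessian of $u_{f_0}$ is negative definite at each point of $Z_0$.
\end{lem}
\begin{proof}
The constants in this proof may depend on $N$ and $n$. Set
$$b=tq^2,\qquad v=-\frac{(t-1)^2}{t}-\frac{(q-1)^2}{q}+\sum_{j=1}^n\Big(\frac{s_j^2}{q}-1\Big)^2.$$
Then $bv$ is a polynomial of degree $7$. We shall take $f_0=b-\eta bv$ with $\eta>0$ small. Evidently $f_0=1$ on $Z_0$.

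The compact set $W=\{u_b\ge1/2\}$ lies in the chart $x_0=1$, because $x_0$ divides $\tilde b$. On $W$ the functions $t$ and $q$ are bounded away from zero, and
$$u_b=A(|t|^2,\rho)\Big(\frac{|q|}{\rho}\Big)^4,\qquad A(\alpha,\rho)=\alpha\rho^4\Big(\frac{N-5+\alpha+4\rho}{N}\Big)^{-N}.$$
In the variables $\log\alpha$ and $\log\rho$, the function $\log A$ has negative definite Hessian. At $\alpha=\rho=1$ it vanishes together with its gradient. Since also $|q|\le\rho$, both factors of $u_b$ are at most $1$, and
\begin{equation}\label{eq:deficit}
(|t|-1)^2+(\rho-1)^2+(\rho-|q|)\le C(1-u_b)\quad\text{on }W.
\end{equation}

Now put
$$E=\frac{|t-1|^2}{|t|}+\frac{|q-1|^2}{|q|}+\sum_{j=1}^n\Big|\frac{s_j^2}{q}-1\Big|^2,$$
so that $|v|\le E$. We claim that
\begin{equation}\label{eq:real}
E-\re v\le C_1(1-u_b)\quad\text{on }W.
\end{equation}
For a complex number $w\ne0$,
$$\frac{|w-1|^2}{|w|}+\re\frac{(w-1)^2}{w}=\frac{(|w|-1)^2}{|w|}\,(1+\cos\arg w).$$
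With (\ref{eq:deficit}), this controls the first two terms of $E-\re v$. For the others let $w_j=s_j^2/q$. Then
$$|w_j-1|^2-\re\big((w_j-1)^2\big)=2(\im w_j)^2\le4|w_j|(|w_j|-\re w_j),$$
and $\sum_j(|w_j|-\re w_j)=n(\rho-|q|)/|q|$. Another use of (\ref{eq:deficit}) proves (\ref{eq:real}).

Choose $\eta$ so small that $2\eta C_1\le1$, that $\eta E\le1$ on $W$, and that $u_{f_0}\le3/4$ outside $W$. The last choice is possible since $u_{f_0}\to u_b$ uniformly as $\eta\to0$. On $W$ we then have
$$u_{f_0}=u_b(1-2\eta\re v+\eta^2|v|^2)\le u_b(2-u_b-\eta E)\le1-\frac\eta2E.$$
Finally, $E\ge c\big(|t-1|^2+\sum_j|s_j^2-1|^2\big)$ on $W$ for some $c>0$. The right side vanishes only on $Z_0$, and near $Z_0$ it dominates a multiple of the squared distance to $Z_0$. The lemma follows.
\end{proof}

The next lemma lets us move the peaks from $Z_0$ to $Z_\eps$. It matters that the increase in degree does not depend on $n$.

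\begin{lem}\label{lem:hermite}
Let $p,p_0,\ldots,p_n$ be polynomials of degree at most $l$ which vanish on $Z_0$. There are polynomials $r_\eps$ of degree at most $l+6$, tending to $0$ as $\eps\to0$, such that on $Z_\eps$
$$r_\eps=p,\qquad\partial_tr_\eps=p_0,\qquad\partial_{s_j}r_\eps=p_j\quad(1\le j\le n).$$
\end{lem}
\begin{proof}
On $Z_\eps$ we have
\begin{equation}\label{eq:relations}
t-1=i\eps L(t+1),\qquad(1-i\eps L)(t+1)=2.
\end{equation}
Define
$$\hat p=iL(t+1)\,\frac{p(t,s)-p(1,s)}{t-1}.$$
This is a polynomial of degree at most $l+1$, independent of $\eps$. Since $p(1,s)=0$ on the cube, (\ref{eq:relations}) gives $p=\eps\hat p$ on $Z_\eps$. Define $\hat p_0,\ldots,\hat p_n$ in the same way.

For $1\le j\le n$ let $e_j=(s_j^3-s_j)/2$, and let
$$e_0=\frac{t+1}{2}\Big(t-1-i\eps L(t+1)+i\eps(t+1)\sum_{j=1}^ne_j\Big).$$
These polynomials have degree at most $5$ and vanish on $Z_\eps$. At the points of $Z_\eps$ we have $de_j=ds_j$ and, by (\ref{eq:relations}), $de_0=dt$. Hence
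$$r_\eps=\eps\Big(\hat p+(\hat p_0-\partial_t\hat p)e_0+\sum_{j=1}^n(\hat p_j-\partial_{s_j}\hat p)e_j\Big)$$
has the required properties.
\end{proof}

\begin{lem}\label{lem:noinverse}
If $\eps\ne0$, no polynomial $h(t,s)$ of degree at most $D$ satisfies $th=1$ on $Z_\eps$.
\end{lem}
\begin{proof}
Suppose that $h$ does. Permutations of $s_1,\ldots,s_n$ preserve $Z_\eps$, so we may average $h$ over them. On the cube write $s_j=1-2\beta_j$ with $\beta_j\in\{0,1\}$. A polynomial in $s$ of degree at most $D$ is there a combination of products of $m\le D$ distinct $\beta_j$. Such a product averages to $\binom{(n-L)/2}{m}/\binom nm$, a polynomial in $L$ of degree $m$. Thus there are polynomials $c_0,\ldots,c_D$ of degree at most $D$ with
$$\sum_{k=0}^Dt^{k+1}c_k(L)=1\quad\text{on }Z_\eps.$$
Clearing denominators, we get
$$\sum_{k=0}^D(1+i\eps y)^{k+1}(1-i\eps y)^{D-k}c_k(y)=(1-i\eps y)^{D+1}$$
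for the $n+1$ values $y=-n,-n+2,\ldots,n$. Both sides have degree at most $2D+1=n$, so they agree identically. At $y=i/\eps$ this reads $0=2^{D+1}$, a contradiction.
\end{proof}

\begin{prop}\label{prop:block}
For every $M\ge1$ there is a block of order $M$.
\end{prop}
\begin{proof}
Let $a\in\{1,M+1\}$. By Lemma \ref{lem:peak} and (\ref{eq:critical}), the polynomials
$$p=t^a-f_0,\qquad p_0=t^{a-1}-\partial_tf_0,\qquad p_j=\frac4ns_jt^a-\partial_{s_j}f_0$$
vanish on $Z_0$. Their degrees are at most $M+6$. Add to $f_0$ the polynomial $r_\eps$ of Lemma \ref{lem:hermite}, and call the result $f_\eps$ when $a=1$ and $g_\eps$ when $a=M+1$. Both have degree at most $N$ and tend to $f_0$ as $\eps\to0$. On $Z_\eps$ both satisfy (\ref{eq:critical}), and
$$f_\eps=t,\qquad g_\eps=t^{M+1}.$$

Write $u=u_{f_\eps}$ and $u'=u_{g_\eps}$. We claim that for small $\eps$
\begin{equation}\label{eq:compare}
|u'-u|\le\tfrac14(1-u)\quad\text{on }\mathbb P^{n+1}.
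\end{equation}
Choose disjoint Euclidean balls about the points of $Z_0$ on which the Hessian of $u_{f_0}$ is at most $-4c\,\mathrm{Id}$, where $c>0$. For small $\eps$, each ball contains one point $y_\eps$ of $Z_\eps$, and the Hessian of $u$ is at most $-2c\,\mathrm{Id}$ on the ball. At $y_\eps$ we have $u=u'=1$ and $du=du'=0$. Taylor's formula gives, throughout the ball,
$$1-u(y)\ge c|y-y_\eps|^2,\qquad|u'(y)-u(y)|\le C\|u'-u\|_{C^2}|y-y_\eps|^2.$$
Outside the balls, $1-u$ has a positive lower bound independent of small $\eps$. Since $\|u'-u\|_{C^2}\to0$, the claim follows.

Fix such an $\eps\ne0$, and let $F=\tilde f_\eps$ and $G=\tilde g_\eps$. By (\ref{eq:compare}) we have $u\le1$ and $u'\le1$. Where $u\ge1/4$,
$$u'\ge u-\tfrac14(1-u)\ge u^2.$$
On the sphere $\{\|x\|_\pi=1\}$ we have $u=|F|^2$ and $u'=|G|^2$, so this is Condition A.

For each $(t,s)\in Z_\eps$ choose $\omega\in\T$ with $\omega^Nt=1$, and let $Z$ consist of the points $\omega(1,t,s)$. On $Z$ we have $F=1$ and $G=t^M$. Suppose that $h$ is homogeneous of degree $mN$, with $0\le m<M$, and that $Gh=1$ on $Z$. Then
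$$t\cdot t^{M-m-1}h(1,t,s)=1\quad\text{on }Z_\eps.$$
The polynomial $t^{M-m-1}h(1,t,s)$ has degree at most $MN=D$, contrary to Lemma \ref{lem:noinverse}. So $(F,G,Z)$ is a block of order $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Take $\lambda$ from Lemma \ref{lem:A}, put $\tau=\sqrt\lambda$, and choose $M$ with $(1-\tau)/(2\tau^M)\ge K$. Let $P,Q$ be given by Propositions \ref{prop:block} and \ref{prop:amplify}. The pair (\ref{eq:pair}) has the stated property, and therefore $C(\D^d,\delta)\ge K$ and $C(\B_d,\delta)\ge K$. Both constants are nondecreasing in $d$, since a corona pair can be extended by a coordinate projection and a solution can be restricted.
\end{proof}

\section{The corona of an infinite dimensional ball}

We now multiply infinitely many of the preceding pairs together. For this the unit ball must contain independent copies of the finite dimensional examples, in the following sense.

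\vskip2mm
\noindent{\bf Condition B.} {\it For all sequences of integers $d_k\ge1$ and numbers $r_k\in(0,1)$, $\eps_k>0$, there are holomorphic maps
$$\Psi_k:B_X\to\sqrt{d_k}\,\B_{d_k},\qquad\sigma_k:r_k\D^{d_k}\to B_X$$
such that $\Psi_k\circ\sigma_k$ is the identity, $\Psi_l\circ\sigma_k\equiv\Psi_l(0)$ for $l\ne k$, and $|\Psi_k(0)-\one|<\eps_k$.}

\begin{prop}\label{prop:glue}
If $X$ satisfies Condition B and $0<\delta<1$, then there is a $\delta$-corona pair on $B_X$ for which (\ref{eq:bezout}) has no bounded holomorphic solution.
\end{prop}
\begin{proof}
Take $\lambda$ from Lemma \ref{lem:A} and put $\tau=\lambda^{1/4}$. By Propositions \ref{prop:block} and \ref{prop:amplify}, for each $k$ we can choose $d_k,r_k,P_k,Q_k$ so that the lower bound in Proposition \ref{prop:amplify} is at least $k$. Since $P_k(\one)=Q_k(\one)=1$, Condition B provides maps for which the numbers $a_k=P_k(\Psi_k(0))$ and $b_k=Q_k(\Psi_k(0))$ satisfy
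\begin{equation}\label{eq:sum}
\sum_k\big(|1-a_k|+|1-b_k|\big)\le1-\sqrt\lambda.
\end{equation}

If $h:B_X\to\overline\D$ is holomorphic, then $1-h$ has nonnegative real part. The Herglotz formula, applied on complex lines through the origin, gives
\begin{equation}\label{eq:harnack}
|1-h(x)|\le\frac{1+\|x\|}{1-\|x\|}\,|1-h(0)|.
\end{equation}
Hence the products
$$P=\prod_kP_k\circ\Psi_k,\qquad Q=\prod_kQ_k\circ\Psi_k$$
converge uniformly on each ball of radius less than $1$, and are holomorphic on $B_X$. By Lemma \ref{lem:A} they satisfy Condition A, and (\ref{eq:pair}) is a $\delta$-corona pair.

Suppose that $g_1,g_2$ are holomorphic and solve (\ref{eq:bezout}). We have
$$P\circ\sigma_k=\alpha_kP_k,\qquad Q\circ\sigma_k=\beta_kQ_k,$$
where $\alpha_k=\prod_{l\ne k}a_l$ and $\beta_k=\prod_{l\ne k}b_l$. Here $|\beta_k|\le1$, and (\ref{eq:sum}) gives $|\alpha_k|\ge\sqrt\lambda$. The function $g=\beta_k\,g_2\circ\sigma_k$ satisfies $Q_kg=1$ on $\{P_k=\lambda/\alpha_k\}$, and $0<|\lambda/\alpha_k|\le\tau^2$. Therefore $\sup|g_2|\ge k$ for every $k$.
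\end{proof}

To handle $\ell^p$ for $p\ne2,\infty$ we use a known result on the squeezing function.

\begin{lem}[\cite{DGZ,KZ}]\label{lem:squeeze}
Let $\Omega\subset\C^d$ be a bounded domain whose boundary is $C^2$ near $\xi\in\partial\Omega$. Suppose that $\Omega$ lies in a Euclidean ball whose boundary passes through $\xi$. Then for each $s<1$, and each $a\in\Omega$ sufficiently close to $\xi$, there is an injective holomorphic map $\psi:\Omega\to\B_d$ with $\psi(a)=0$ and $\psi(\Omega)\supset s\B_d$.
\end{lem}

\begin{lem}\label{lem:lp}
The spaces $c_0$ and $\ell^p$, $1\le p\le\infty$, satisfy Condition B.
\end{lem}
\begin{proof}
Choose disjoint sets of coordinates of sizes $d_k$. The corresponding projections are contractive and annihilate one another. It therefore suffices to find, for given $d,r,\eps$, an injective holomorphic map $\psi$ from the unit ball of $\ell^p_d$ into $\sqrt d\,\B_d$, whose image contains $r\D^d$ and which satisfies $|\psi(0)-\one|<\eps$. Indeed, $\Psi_k$ is then the $k$-th projection followed by such a map, and $\sigma_k$ is its inverse followed by the inclusion.

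For $p=\infty$ and for $c_0$, take an automorphism of $\D^d$. For $p=2$, take $\sqrt d$ times an automorphism of $\B_d$.

For the other exponents, rescale the ball to $\Omega=\{d^{-1}\sum|z_j|^p<1\}$, whose boundary is smooth near $\one$. Use the affine coordinates
$$\zeta=1-\frac1d\sum_jz_j,\qquad w=z-(1-\zeta)\one\in\one^\perp.$$
On $\Omega$ we have $\sum|z_j|<d$, and therefore
$$\re\zeta>\frac1d\sum_j(|z_j|-\re z_j)\ge\frac{|\im z|^2}{2d^2}=\frac{d(\im\zeta)^2+|\im w|^2}{2d^2}.$$
Put $\zeta'=\zeta+(8d^2)^{-1}\sum_jw_j^2$. The last inequality yields
$$\re\zeta'\ge\tfrac12\re\zeta+\frac{|w|^2}{8d^2}.$$
As $\Omega$ is bounded, it also yields $|\zeta|^2\le C\re\zeta$. Consequently $|\zeta'|^2+|w|^2<2R\re\zeta'$ on $\Omega$ for some $R$. So the polynomial automorphism $z\mapsto(\zeta',w)$ carries $\Omega$ into a ball whose boundary passes through the image of $\one$.

Take $s$ close to $1$ and $a\in\Omega$ close to $\one$. Lemma \ref{lem:squeeze} gives an injective holomorphic $\psi:\Omega\to\B_d$ with $\psi(a)=0$ and $\psi(\Omega)\supset s\B_d$. Let $\|\cdot\|$ be the norm with unit ball $\Omega$. We claim that $|\psi(0)|\ge s\|a\|$. This is clear if $|\psi(0)|\ge s$. Otherwise let $\varphi$ be the automorphism of $\B_d$ exchanging $0$ and $\psi(0)/s$. The map $z\mapsto\psi^{-1}(s\varphi(z))$ sends $0$ to $0$ and $\psi(0)/s$ to $a$, so the claim follows from the Schwarz lemma. Thus $|\psi(0)|$ can be made arbitrarily close to $1$. Composing $\psi$ with a suitable unitary and multiplying by $\sqrt d$ gives the required map.
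\end{proof}

\begin{lem}\label{lem:renorm}
Every infinite dimensional complex Banach space has an equivalent norm satisfying Condition B.
\end{lem}
\begin{proof}
Choose a normalized basic sequence $(e_i)$. Extend its coordinate functionals to uniformly bounded functionals $e_i^*$ on the whole space $X$. Divide the indices into finite groups so that each size occurs infinitely often. For a group $I=\{i_1,\ldots,i_d\}$, define $T_I:X\to\C^d$ and $J_I:\C^d\to X$ by
$$T_Ix=\Big(e_{i_1}^*(x),\frac{e_{i_2}^*(x)}d,\ldots,\frac{e_{i_d}^*(x)}d\Big),\qquad J_Iz=z_1e_{i_1}+d\sum_{j=2}^dz_je_{i_j}.$$
The $T_I$ are uniformly bounded for the Euclidean norm. Moreover $T_IJ_I=\mathrm{Id}$, and $T_{I'}J_I=0$ for $I'\ne I$. Let $B$ be the open unit ball of the equivalent norm
$$\|x\|'=\max\Big\{\tfrac12\|x\|,\ \sup_I|T_Ix|\Big\}.$$
Then $T_I(B)\subset\B_d$. Also $J_Iz\in B$ for every $z\in\B_d$ sufficiently close to $\xi=(1,0,\ldots,0)$.

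Let $\varphi_t$ be the involutive automorphism of $\B_d$ exchanging $0$ and $t\xi$. As $t\uparrow1$, it converges to $\xi$ uniformly on $r\B_d$. Let $U$ be a unitary with $\sqrt d\,U\xi=\one$. For $t$ close to $1$, the maps
$$\Psi(x)=\sqrt d\,U\varphi_t(T_Ix),\qquad\sigma(z)=J_I\varphi_t(U^{-1}z/\sqrt d)$$
send $B$ into $\sqrt d\,\B_d$ and $r\D^d$ into $B$. They satisfy $\Psi\circ\sigma=\mathrm{Id}$ and $\Psi(0)=t\one$. Using distinct groups for distinct $k$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:glue} and Lemmas \ref{lem:lp} and \ref{lem:renorm} give a corona pair generating a proper ideal of $H^\infty(B_X)$. Some character annihilates this ideal. It is not in the closure of the point evaluations, because $\max\{|f_1|,|f_2|\}\ge\delta$ on $B_X$.
\end{proof}

We close the section with two further settings to which the result applies.

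\begin{exam}
The maps $\sigma_k$ of Lemma \ref{lem:lp} take values in the finitely supported sequences. Hence Condition B holds for $X$ whenever there are contractions $J$, from the finitely supported sequences of $\ell^p$ into $X$, and $T:X\to\ell^p$, such that $TJ$ is the inclusion. Disjointly supported functions give such maps for each infinite dimensional $L^p(\mu)$ and $C(K)$. The corona theorem therefore fails on the unit balls of all these spaces.
\end{exam}

\begin{exam}
Let $\mathcal H^\infty$ be the algebra of Dirichlet series $f(s)=\sum a_nn^{-s}$ that are bounded on $\re s>0$. Bohr's correspondence identifies it with $H^\infty(B_{c_0})$ \cite{HLS}. The half-plane is known not to be dense in its maximal ideal space \cite{MQ}. Theorem \ref{thm:main} shows that adding all twists $f^\chi(s)=\sum a_n\chi(n)n^{-s}$ does not help. There are $f_1,f_2$ generating a proper ideal such that $|f_1^\chi(s)|+|f_2^\chi(s)|\ge\delta$ for all $\re s>0$ and all completely multiplicative $\chi$ with $|\chi|\le1$.
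\end{exam}

\section{The spectrum of a Beurling quotient module}

On the polydisc the blocks of Section 3 can be replaced by a single M\"obius function, and the estimates become explicit. Put
$$\phi(z)=\frac{2z-1}{2-z},\qquad P_d=z_1\cdots z_d,\qquad Q_d=\phi(z_1)\cdots\phi(z_d).$$

\begin{lem}\label{lem:explicit}
\begin{itemize}
\item[1)] For $1/2<\lambda<1$ there is $\delta>0$, independent of $d$, such that $(P_d-\lambda)/(1-\lambda P_d)$ and $Q_d$ form a $\delta$-corona pair on $\D^d$.
\item[2)] Let $0<\theta<1/2$ and $0<\lambda<4^{-\theta}$. If $g_1,g_2\in H^2(\D^d)$ satisfy $(P_d-\lambda)g_1+Q_dg_2=1$, then
$$\|g_2\|\ge(1-4^\theta\lambda)(3d/8)^\theta.$$
\end{itemize}
\end{lem}
\begin{proof}
1) Fix $r\in(1/2,\lambda)$, and choose $l$ so that $|\phi(z)|\ge r^l$ for $|z|=r$. The function $\phi$ has no zeros in the annulus $r\le|z|\le1$. By the maximum principle, $|\phi(z)|\ge|z|^l$ there. Hence $|P_d|\ge r$ implies $|Q_d|\ge r^l$. If $|P_d|<r$, the first function of the pair has modulus at least $(\lambda-r)/2$.

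2) Let $k=\sum_{m\ge0}\lambda^mP_d^m$. Then $M_{P_d}^*k=\lambda k$, so
$$1=\langle1,k\rangle=\langle g_2,M_{Q_d}^*k\rangle.$$
In one variable, $I-M_\phi M_\phi^*$ is the projection onto the reproducing kernel at $1/2$. Thus $\|M_\phi^*z^m\|^2=1-\frac34\,4^{-m}$. Using $e^{-x}\le x^{-\theta}$ for $x>0$, we get
$$\|M_{Q_d}^*P_d^m\|=\Big(1-\frac34\,4^{-m}\Big)^{d/2}\le\exp\Big(-\frac{3d}8\,4^{-m}\Big)\le\Big(\frac{3d}8\Big)^{-\theta}4^{m\theta}.$$
Summing over $m$ gives $\|M_{Q_d}^*k\|\le(3d/8)^{-\theta}(1-4^\theta\lambda)^{-1}$, which proves 2).
\end{proof}

\begin{lem}\label{lem:upper}
With $C_0=C(\D,\delta)$, we have $C_2(d,\delta)\le(1+2C_0\sqrt d)/\delta$.
\end{lem}
\begin{proof}
Let $f=(f_1,f_2)$ be a $\delta$-corona pair and let $h\in H^2(\D^d)$. By Cartan's Theorem B there is a holomorphic $\gamma=(\gamma_1,\gamma_2)$ with $f_1\gamma_1+f_2\gamma_2=h$. By dilating, and taking a weak limit at the end, we may assume that $f,h,\gamma$ are holomorphic near $\overline\D^d$. Then
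$$\gamma=\frac{h\bar f}{|f|^2}+v\,(f_2,-f_1),\qquad\text{where }v=\frac{\gamma_1\bar f_2-\gamma_2\bar f_1}{|f|^2}.$$

Fix all variables except $z_i$ on $\T$. Carleson's theorem gives $\beta_1,\beta_2$, holomorphic in $z_i$ and bounded by $C_0$, with $f_1\beta_1+f_2\beta_2=1$. The function
$$\gamma_1\beta_2-\gamma_2\beta_1=v+h\,\frac{\bar f_1\beta_2-\bar f_2\beta_1}{|f|^2}$$
is bounded and holomorphic in $z_i$, and differs from $v$ by at most $\sqrt2C_0|h|/\delta$. Let $\Pi_i$ be the Riesz projection in $z_i$. Integrating over the other variables, we obtain
$$\|(I-\Pi_i)v\|\le\sqrt2C_0\|h\|/\delta.$$
The projections commute, so $\Pi=\Pi_1\cdots\Pi_d$ satisfies $I-\Pi\le\sum_i(I-\Pi_i)$. Therefore $\|(I-\Pi)v\|\le\sqrt{2d}\,C_0\|h\|/\delta$. Since $\delta\le|f|\le\sqrt2$, the solution $g=\gamma-(\Pi v)(f_2,-f_1)$ obeys the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hardy}]
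1) The upper bound is Lemma \ref{lem:upper}. The lower bounds follow from Lemma \ref{lem:explicit} on choosing $1/2<\lambda<4^{-\theta}$.

2) It suffices to consider $\zeta=0$. Suppose that $\inf(|\Theta|+|f|)>0$. Then $S_f$ is onto by Lemma \ref{lem:upper}. If $S_fh=0$, then $fh=\Theta h'$ for some $h'\in H^2$. The function $h/\Theta=h'/f$ is holomorphic and is dominated by a multiple of $|h|+|h'|$. Hence $h\in\Theta H^2$, and so $h=0$.

Conversely, suppose that $\Theta(z_n)\to0$ and $f(z_n)\to0$. The normalized reproducing kernel $k_n$ at $z_n$ has distance $|\Theta(z_n)|$ from the quotient module, and $\|M_f^*k_n\|=|f(z_n)|$. So $S_f^*$ is not bounded below.

3) Let $a_j=1-4^{-j}$ and $b_j(z)=(z+a_j)/(1+a_jz)$. With $\lambda=3/5$, define
$$P=\prod_{j=1}^\infty b_j(z_j),\qquad Q=\prod_{j=1}^\infty\phi(b_j(z_j)),\qquad\Theta=\frac{P-\lambda}{1-\lambda P}.$$
The series $\sum(1-a_j)$ and $\sum(1-\phi(a_j))$ converge. By (\ref{eq:harnack}), the products define elements of $H^\infty(B_{c_0})$. They also converge in $L^2(\T^\infty)$. Indeed, the squared distance between the partial products of $P$ of lengths $d<d'$ is $2-2\prod_{d<j\le d'}a_j$, and similarly for $Q$. Hence $P,Q,\Theta$ are inner. Passing to the limit in Lemma \ref{lem:explicit} 1) shows that $(\Theta,Q)$ is a corona pair.

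Suppose that $S_Q$ were onto. By the open mapping theorem, there would be $C$ such that each unit vector $h\in H^2(\D^\infty)$ can be written as
\begin{equation}\label{eq:onto}
h=(P-\lambda)g_1+Qg_2,\qquad\|g_2\|\le C.
\end{equation}
Let $U_d$ be the unitary operator on $H^2(\D^d)$ given by
$$(U_dg)(z)=g\big(b_1(z_1),\ldots,b_d(z_d)\big)\prod_{j=1}^d\frac{(1-a_j^2)^{1/2}}{1+a_jz_j}.$$
Take $h=U_d1$ in (\ref{eq:onto}). Set $z_j=0$ for $j>d$, which does not increase norms, and then apply $U_d^{-1}$. This gives $g_1',g_2'\in H^2(\D^d)$ with
$$(\alpha_dP_d-\lambda)g_1'+\beta_dQ_dg_2'=1,\qquad\|g_2'\|\le C,$$
where $\alpha_d=\prod_{j>d}a_j$ and $\beta_d=\prod_{j>d}\phi(a_j)\le1$. For large $d$ we have $\lambda/\alpha_d\le2/3<4^{-1/4}$. Lemma \ref{lem:explicit} 2), with $\theta=1/4$, now yields
$$C\ge\Big(1-\frac{2\sqrt2}{3}\Big)\Big(\frac{3d}{8}\Big)^{1/4}$$
for all large $d$. This is impossible, so $S_Q$ is not invertible.
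\end{proof}

\end{document}
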